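\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Definitions and Notation}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[The Upper Bound Theorem for pseudomanifolds]
{The Upper Bound Theorem for pseudomanifolds\\
with vanishing middle homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

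\begin{abstract}
We consider a question that goes back to Kalai: If every
even-dimensional link of an orientable pseudomanifold has zero middle
homology, are its face numbers bounded by those of the corresponding
cyclic polytope? This was proved by Novik for homology manifolds, and
by Hersh-Novik for odd-dimensional pseudomanifolds with isolated
singularities. We prove it in every dimension and with no restriction
on the singular locus. We also bound the face numbers of an arbitrary
even-dimensional pseudomanifold, and we show by example that two
natural weakenings of the hypothesis do not suffice. The method resembles
an approach used by Rogers for the index of reducibility of parameter
ideals.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Delta$ be a simplicial complex of dimension $d-1\geq 1$ with $n$
vertices, and let $f_i(\Delta)$ be the number of its $i$-dimensional
faces. We say that $\Delta$ \emph{satisfies the upper bound} if
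\[
f_i(\Delta)\leq f_i(C(n,d)) \qquad\text{for } 0\leq i\leq d-1,
\]
where $C(n,d)$ is the cyclic $d$-polytope with $n$ vertices.

We fix a field $k$ and write $\beta_i$ for reduced Betti numbers over
$k$. We call $\Delta$ a \emph{pseudomanifold} if all of its facets have
$d$ vertices and each face with $d-1$ vertices lies in exactly two
facets. No connectivity is assumed. An \emph{orientation} is a
$(d-1)$-cycle over $k$ in which every facet has a nonzero coefficient.
Thus every pseudomanifold is orientable when $k$ has characteristic
two. We count $\Delta$ among its own links, as the link of the empty
face.

In 1970, P. McMullen proved Motzkin's conjecture that boundaries of
simplicial polytopes satisfy the upper bound \cite{Mc}. V. Klee had
earlier proposed the same bound for all Eulerian complexes, and had
proved it when $n$ is large compared with $d$ \cite{K}. In 1975,
R. Stanley obtained the bound for all triangulated spheres from the
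Cohen-Macaulay property of their face rings \cite{St}.

The face ring of a manifold need not be Cohen-Macaulay, but its local
cohomology modules below the top one have finite length. Building on
P. Schenzel's study of such rings \cite{Sc}, I. Novik extended
Stanley's theorem to a large class of manifolds in 1998. Four years
later, P. Hersh and Novik allowed isolated singularities in odd
dimension. Their results include the following:

\begin{theorem}[Novik, Hersh-Novik]\label{known}
Let $\Delta$ be an orientable pseudomanifold in which every link of
even dimension $2q\geq 2$ satisfies
\begin{equation}\label{novik}
\beta_q\leq 2\beta_{q-1}+2\sum_{i=1}^{q-3}\beta_i .
\end{equation}
Suppose either that $\Delta$ is a homology manifold, or that $\Delta$
has odd dimension and the links of its vertices are homology
manifolds. Then $\Delta$ satisfies the upper bound.
\end{theorem}

\begin{proof}
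See \cite{N} and \cite{HN}.
\end{proof}

Some restriction on middle homology is needed, as the torus with seven
vertices shows. G. Kalai conjectured that such a restriction, imposed
on every even-dimensional link, makes any further hypothesis on the
singularities unnecessary; see \cite[Section 7]{N} and \cite{HN}. We
will see that inequality \eqref{novik} is too weak for this purpose.
We therefore take the conjecture in its basic form, in which the middle
homology is zero. We say that $\Delta$ has \emph{vanishing middle
homology} if $\beta_q(\lk\sigma)=0$ for every face $\sigma$ whose link
has even dimension $2q\geq2$.

\begin{question}\label{question}
Does every orientable pseudomanifold with vanishing middle homology
satisfy the upper bound?
\end{question}

The singular locus of such a complex may have any dimension. For
instance, the join of a triangulation of $S^1\times S^{j+3}$ with the
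boundary of a $(j+1)$-simplex has vanishing middle homology, and it is
singular along a $j$-sphere. Face numbers in the presence of isolated
singularities were studied further by Novik and E. Swartz \cite{NS2}.
As far as we know, however, Theorem \ref{known} is the best previous
result on Question \ref{question}. Our main result is a complete
answer.

\begin{theorem}\label{main}
Every orientable pseudomanifold with vanishing middle homology
satisfies the upper bound.
\end{theorem}

\begin{proof}
See Theorems \ref{even} and \ref{odd}.
\end{proof}

The same method gives an inequality with no hypothesis on homology. For
a face $\sigma$ we set $\bar\beta_u(\sigma)=\beta_u(\lk\sigma)-1$ if
$u=\dim\lk\sigma$, and $\bar\beta_u(\sigma)=\beta_u(\lk\sigma)$
otherwise. In Theorem \ref{general} we prove that every orientable
pseudomanifold of dimension $2r$ satisfies
\begin{equation}\label{error}
f_i(\Delta)\leq f_i(C(n,2r+1))+
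\sum_{\substack{\sigma\in\Delta\\ |\sigma|\leq r}}
\binom{i-|\sigma|}{i-r}\binom{2r+1-|\sigma|}{2r-i}\,\bar\beta_r(\sigma)
\end{equation}
for $r\leq i\leq 2r$. For a manifold only the empty face contributes,
and one obtains a bound of the kind found in \cite{N}.

Our method resembles the approach of M. Rogers \cite{R} to the index
of reducibility of a parameter ideal $\mathfrak q$ on a module $M$,
which builds on work of Goto-Suzuki and Goto-Sakurai \cite{GSu,GS}.
Rogers compares $M/\mathfrak qM$ with the top local cohomology module
of $M$, and expresses the defect of the comparison through the lower
local cohomology. The count then needs surjectivity of the comparison
map in only one place, namely on the socles. The connection between
such socle computations and face numbers of manifolds is due to
Novik-Swartz \cite{NS1}.

We cannot use the results of these papers,
because our lower local cohomology modules need not have finite length.
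For $\Delta$ of dimension $2r$, an orientation lets us compare the
quotient of the face ring by part of a system of parameters with the
dual of its top local cohomology. In Section \ref{algebra} we show that
the face numbers are controlled by the defect of these comparison maps
in the single degree $r$. In Section \ref{squarefree} we decompose the
complex that measures the defect, and in Section \ref{proofs} we deduce
that the defect in degree $r$ is zero.

We close with two examples in dimension four. They show that Theorem
\ref{main} becomes false if homology is replaced by intersection
homology, or if vanishing is replaced by \eqref{novik}. Klee's
conjecture on Eulerian complexes is a different problem, and we do not
settle it.

\section{Background and a Bound for Graded Modules}\label{algebra}

Extending the field affects neither Betti numbers nor orientability, so
we assume from now on that $k$ is infinite.

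\begin{notation}
Until the end of the proof of Theorem \ref{general}, we fix $r\geq1$
and set $d=2r+1$.
\begin{enumerate}
\item We write $[M]_a$ for the component of degree $a$ of a graded
module $M$, and $\m$ for the homogeneous maximal ideal of the
polynomial ring in use.

\item A linear form is \emph{filter-regular} on a finitely generated
graded module $M$ if it is a nonzerodivisor on $M/\HH^0_\m(M)$. This
holds for all linear forms outside finitely many proper subspaces.

\item A polytope is \emph{$r$-neighborly} if every set of $r$ vertices
spans a face. All $r$-neighborly simplicial $d$-polytopes with $n$
vertices have the same face numbers as $C(n,d)$, namely
\begin{equation}\label{cyclic}
f_i(C(n,d))=\sum_{b=0}^{r}\binom{n-d+b-1}{b}
\left[\binom{d-b}{2r-i}+\binom{b}{2r-i}\right].
\end{equation}
For $i<r$ this number is $\binom{n}{i+1}$. See \cite[Chapter 8]{Z}.
\end{enumerate}
\end{notation}

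Let $P=k[\theta_1,\ldots,\theta_d]$ be a standard graded polynomial
ring, and let $M$ be a finitely generated $\mathbb N$-graded
$P$-module. For $0\leq m\leq d$ we set
\[
P_m=P/(\theta_1,\ldots,\theta_m),\qquad Q_m=\Hom_P(M,P_m)(-d).
\]
By local duality, $Q_m$ is a shift of the graded dual of
$\HH^{d-m}_\m(M/(\theta_1,\ldots,\theta_m)M)$. Suppose we are given a
homomorphism $\phi:M\to Q_0$ of degree zero. Let $\phi_m:M\to Q_m$ be
its composition with the natural map $Q_0\to Q_m$, and set
\begin{equation}\label{defect}
G_m=\coker\phi_m,\qquad c_m=\dim_k[\HH^0_\m(G_m)]_r,\qquad
h_b=\dim_k[M/\m M]_b .
\end{equation}
The proof of the next result is an induction on hyperplane sections in
the manner of \cite[Lecture 14]{Mu}.

\begin{proposition}\label{bound}
Suppose $\theta_{m+1}$ is filter-regular on $G_m$ for $0\leq m<d$. Then
for $r\leq i\leq 2r$ we have
\[
\dim_k[\phi_i(M)]_{i+1}\leq
\sum_{b=0}^{r}h_b\left[\binom{d-b}{2r-i}+\binom{b}{2r-i}\right]
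+\sum_{m=i}^{2r}\binom{m-r}{i-r}c_m .
\]
\end{proposition}

\begin{proof}
Let $L$ be the submodule of $M$ generated by the elements of degree at
most $r$. It is a quotient of $\bigoplus_{b=0}^r P(-b)^{h_b}$. Let
$U_m$ be the preimage of $\HH^0_\m(G_m)$ in $Q_m$, and set
\[
N_m=\{g\in U_m:\ g(L)=0\}.
\]
An element of $[Q_m]_a$ sends $[M]_b$ into $[P_m]_{a+b-d}$. Since
$2r<d$, every element of $Q_m$ of degree at most $r$ vanishes on $L$.
Hence $\phi_m(L)\subseteq N_m$ and $[N_m]_r=[U_m]_r$. We put
\[
E_m=N_m/\phi_m(L),\qquad e_m(a)=\dim_k[E_m]_a .
\]
Since $[L]_r=[M]_r$, we have $e_m(r)=c_m$.

At the other extreme, $e_d(a)=0$ for $a>r$. Indeed, $P_d=k$, so an
element of $[Q_d]_a$ is determined by its values on $[M]_{d-a}$, and
this component lies in $L$.

For $m<d$, the natural map $Q_m\to Q_{m+1}$ carries $N_m$ into
$N_{m+1}$ and $\phi_m(L)$ onto $\phi_{m+1}(L)$. We claim that the
resulting sequence
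\begin{equation}\label{section}
E_m(-1)\xrightarrow{\ \theta_{m+1}\ }E_m\longrightarrow E_{m+1}
\end{equation}
is exact. Suppose $g\in N_m$ maps to $\phi_{m+1}(y)$ with $y\in L$.
Then $g-\phi_m(y)$ takes its values in $\theta_{m+1}P_m$. As $P_m$ is a
domain, we may write $g-\phi_m(y)=\theta_{m+1}g'$ with $g'\in Q_m$, and
$g'$ vanishes on $L$. By hypothesis $\theta_{m+1}$ is a nonzerodivisor
on $Q_m/U_m$, so $g'\in U_m$. Thus $g'\in N_m$, which proves the claim.

By \eqref{section} we have $e_m(a)\leq e_m(a-1)+e_{m+1}(a)$. Therefore
\[
e_j(a)\leq\sum_{m=j}^{2r}e_m(a-1)\qquad\text{for } a>r
\text{ and } j\leq 2r.
\]
Induction on $t\geq0$ now gives
$e_j(r+1+t)\leq\sum_{m=j}^{2r}\binom{m-j+t}{t}c_m$. In particular,
\[
e_i(i+1)\leq\sum_{m=i}^{2r}\binom{m-r}{i-r}c_m .
\]

The module $U_i$ contains $\phi_i(M)$, and it has a filtration with
factors $\phi_i(L)$, $E_i$ and $U_i/N_i$. The first factor is a
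quotient of $\bigoplus_{b=0}^r P_i(-b)^{h_b}$. Restriction to $L$
embeds the last factor in $\Hom_P(L,P_i)(-d)$, and hence in
$\bigoplus_{b=0}^r P_i(b-d)^{h_b}$. Since $P_i$ is a polynomial ring in
$2r+1-i$ variables, we have
\[
\dim_k[P_i(-b)]_{i+1}=\binom{d-b}{2r-i},\qquad
\dim_k[P_i(b-d)]_{i+1}=\binom{b}{2r-i}.
\]
Adding the three estimates gives the result.
\end{proof}

\section{Squarefree Complexes}\label{squarefree}

We use K. Yanagawa's squarefree modules \cite{Y1}, and we prove the
facts about them that we need. Under his correspondence between these
modules and sheaves \cite{Y2}, the argument of this section is related
to the middle perversity truncations of Goresky-MacPherson \cite{GM}
and to the duality for Siegel's Witt spaces \cite{Si}.

Let $\Delta$ be a simplicial complex with vertices $1,\ldots,n$, and
give $S=k[x_1,\ldots,x_n]$ its $\mathbb Z^n$-grading. We identify a set
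of vertices with its characteristic vector, and we write
$\mathbf 1=(1,\ldots,1)$. A finitely generated $\mathbb N^n$-graded
module $M$ is \emph{squarefree} if multiplication by $x_v$ from
$M_\alpha$ to $M_{\alpha+\deg x_v}$ is bijective whenever $\alpha_v>0$.
Examples are the face ring $k[\Delta]$, the free modules $S(-\sigma)$,
and the modules
\[
I_\sigma=S/(x_v:\ v\notin\sigma),\qquad J_\sigma=I_\sigma(-\sigma).
\]

We work in the derived category of $\mathbb Z^n$-graded $S$-modules,
with maps of degree zero. Complexes are indexed cohomologically, so
$M[-b]$ is the module $M$ placed in position $b$. We say that an object
is \emph{built from} a family of objects if it is a finite iterated
extension of members of the family.

Let $X$ be a bounded complex of squarefree modules. The components
$X_\alpha$ for which $\alpha$ has at least $s$ nonzero coordinates form
a subcomplex $X_{\geq s}$. By the definition of a squarefree module,
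\begin{equation}\label{layers}
X_{\geq s}/X_{\geq s+1}\cong\bigoplus_{|\sigma|=s}X_\sigma\otimes_kJ_\sigma
\cong\bigoplus_{|\sigma|=s}\ \bigoplus_b\HH^b(X)_\sigma\otimes_kJ_\sigma[-b].
\end{equation}
Thus $X$ is built from the objects $J_\sigma[-b]$, each used
$\dim_k\HH^b(X)_\sigma$ times.

\begin{definition}
Let $\cT$ be the full subcategory of objects $X$ that are isomorphic to
bounded complexes of finite direct sums of the modules $S(-\rho)$, for
sets of vertices $\rho$, and that satisfy $\HH^*(X)_\sigma=0$ for all
sets $\sigma\notin\Delta$. We put
\[
\Omega=S(-\mathbf 1)[n-d],\qquad D(X)=\RHom_S(X,\Omega),\qquad
X^*=D(X)[1].
\]
The \emph{weight} of $J_\sigma[-b]$, of $I_\sigma[-b]$, and of the
vector space $\HH^b(X)_\sigma$ is the integer $2b+|\sigma|-2r$.
\end{definition}

The category $\cT$ is triangulated. The Koszul complex on the variables
$x_v$ with $v\notin\sigma$ shows that $I_\sigma$ and $J_\sigma$ belong
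to $\cT$ for every face $\sigma$, and that
\begin{equation}\label{dual}
(J_\sigma[-b])^*\cong I_\sigma[-(2r-|\sigma|-b)].
\end{equation}
The two objects $J_\sigma[-b]$ and $I_\sigma[-(2r-|\sigma|-b)]$ have
opposite weights. It follows from \eqref{layers} and \eqref{dual} that
$\cT$ is closed under $X\mapsto X^*$. We also have $X^{**}\cong X$.
From now on $\sigma$ and $\tau$ denote faces of $\Delta$.

\begin{lemma}\label{homs}
Let $j$ be an integer.
\begin{enumerate}
\item If $\Hom(J_\sigma,J_\tau[j])\neq0$, then $\sigma\subseteq\tau$
and $j=|\tau|-|\sigma|$.
\item If $\Hom(J_\sigma,I_\tau[j])\neq0$, then $\sigma=\tau$ and $j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a module $M$, the Koszul resolution of $J_\sigma$ computes
$\Hom(J_\sigma,M[j])$ as the $j$th cohomology of a complex whose $j$th
term is the sum of the $M_\rho$ with $\rho\supseteq\sigma$ and
$|\rho|=|\sigma|+j$. For $M=J_\tau$, only $\rho=\tau$ can contribute.
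For $M=I_\tau$, the complex is zero unless $\sigma\subseteq\tau$. In
that case it is the tensor product of $|\tau|-|\sigma|$ copies of the
exact complex $k\xrightarrow{1}k$.
\end{proof}

\begin{lemma}\label{cut}
Suppose $X\in\cT$ has no cohomology of weight zero. Then there is an
exact triangle
\[
X^-\longrightarrow X\longrightarrow X^+\longrightarrow X^-[1]
\]
in which $X^-$ is built from objects $J_\sigma[-b]$ of negative weight
and $X^+$ is built from objects $J_\sigma[-b]$ of positive weight. Only
pairs $(\sigma,b)$ with $\HH^b(X)_\sigma\neq0$ occur.
\end{lemma}

\begin{proof}
Represent $X$ by a bounded complex of squarefree modules. By descending
induction on $s$, we construct such a triangle for $X_{\geq s}$, using
only faces with at least $s$ vertices. For $s>n$ the complex is zero.

Let $A^-$ and $A^+$ be the objects already constructed for
$X_{\geq s+1}$. Write the quotient \eqref{layers} as $B^-\oplus B^+$
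according to the sign of the weight. Then $X_{\geq s}$ is an iterated
extension with successive factors $A^-$, $A^+$, $B^-$, $B^+$.

Suppose there is a nonzero map $J_\sigma[-b]\to J_\tau[-c][1]$ with
$|\tau|>|\sigma|$. By Part 1 of Lemma \ref{homs} we have
$b-c+1=|\tau|-|\sigma|$, and so
\[
(2c+|\tau|)-(2b+|\sigma|)=2-(|\tau|-|\sigma|)\leq1.
\]
A positive weight exceeds a negative weight by at least two. Hence
$\Hom(B^-,A^+[1])=0$, and every extension with successive factors
$A^+$, $B^-$ splits.

The formation of extensions is associative by the octahedral axiom
\cite[Lemme 1.3.10]{BBD}. Therefore $X_{\geq s}$ is also an iterated
extension with successive factors $A^-$, $B^-$, $A^+$, $B^+$. Grouping
the first two and the last two factors gives the required triangle.
\end{proof}

When $X$ is self-dual, its negative part has a second description.

\begin{proposition}\label{selfdual}
Suppose $X\in\cT$ has no cohomology of weight zero and $X^*\cong X$.
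Then the object $X^-$ of Lemma \ref{cut} is a direct summand of an
object built from objects $I_\sigma[-b]$ of negative weight.
\end{proposition}

\begin{proof}
Set $Y=(X^+)^*$ and $Z=(X^-)^*$, so that there is an exact triangle
$Y\to X^*\to Z\to Y[1]$. By \eqref{dual}, $Y$ is built from objects
$I_\tau[-c]$ of negative weight, and $Z$ is built from such objects of
positive weight.

The space $\HH^b(I_\tau[-c])_\sigma$ is nonzero only when $b=c$ and
$\sigma\subseteq\tau$. Thus $Y$ has cohomology only in negative
weights. If $2b+|\sigma|=2r$, then both outer terms of the exact
sequence
\[
\HH^b(X^*)_\sigma\longrightarrow\HH^b(Z)_\sigma\longrightarrow
\HH^{b+1}(Y)_\sigma
\]
are zero. Hence Lemma \ref{cut} applies to $Z$, and gives a triangle
$Z^-\to Z\to Z^+\to Z^-[1]$.

Now $Z^-$ is built from objects $J_\sigma[-b]$ of negative weight,
while $Z$ is built from objects $I_\tau[-c]$ of positive weight. By
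Part 2 of Lemma \ref{homs}, the map $Z^-\to Z$ is zero. Therefore $Z$
is a direct summand of $Z^+$, and $X^-\cong Z^*$ is a direct summand of
$(Z^+)^*$. By \eqref{dual}, this last object has the required form.
\end{proof}

\section{The Upper Bound Theorem}\label{proofs}

Let $\Delta$ be a pseudomanifold of dimension $2r$ with an orientation
$z$, and set $R=k[\Delta]$. Let $\cD$ be the complex with terms
\[
\cD^b=\bigoplus_{\tau\in\Delta,\ |\tau|=d-b}I_\tau\qquad(0\leq b\leq d),
\]
whose differential is formed from the natural surjections
$I_\tau\to I_{\tau\setminus\{v\}}$ with the signs of the simplicial
boundary map.

This is the usual dualizing complex of $R$, up to a shift. We recall
the reason. In the \v{C}ech complex of $R$ on $x_1,\ldots,x_n$, the
components whose multidegree has a positive coordinate form an exact
subcomplex \cite[Section 5.3]{BH}. The graded $k$-dual of the quotient
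is $\cD[d]$. Local duality over $S$ therefore gives $\cD\cong D(R)$.

The component $\cD_\sigma$ is the augmented chain complex of
$\lk\sigma$, with the chains of dimension $u$ in position
$2r-|\sigma|-u$. In particular $z$ is a cycle of multidegree zero in
$\cD^0$. We let $\phi:R\to\cD$ be the map with $\phi(1)=z$, and we let
$C$ be its mapping cone. Both $R$ and $\cD$ belong to $\cT$ by
\eqref{layers}, and hence so does $C$.

\begin{lemma}\label{cone}
The complex $C$ has the following properties.
\begin{enumerate}
\item We have
$\dim_k\HH^b(C)_\sigma=\bar\beta_{2r-|\sigma|-b}(\sigma)$. In
particular, $\HH^b(C)=0$ for $b<0$.
\item If $\Delta$ has vanishing middle homology, then $C$ has no
cohomology of weight zero.
\item $C^*\cong C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In multidegree $\sigma$, the map $\phi$ sends the generator of
$R_\sigma\cong k$ to the orientation of $\lk\sigma$ induced by $z$.
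This is a nonzero cycle of top dimension, and Part 1 follows.

If $2b+|\sigma|=2r$ and $b\geq0$, then $\lk\sigma$ has dimension $2b$,
and $\HH^b(C)_\sigma$ has dimension $\bar\beta_b(\sigma)$. For $b>0$
this number is zero by hypothesis. For $b=0$ it is zero because the
link consists of two points. This proves Part 2.

For Part 3, regard $\phi:R\to D(R)$ as a pairing
$R\otimes^{\mathrm L}_SR\to\Omega$. Under the biduality
$D(D(R))\cong R$, the map $D(\phi)$ corresponds to the same pairing
with its arguments interchanged. A finitely generated graded $R$-module
$M$ has dimension at most $d$, so $\Hom(M[j],\Omega)=0$ for $j>0$.
Applying this to the modules $\operatorname{Tor}^S_j(R,R)$, we see that
the pairing factors through the multiplication map
$R\otimes^{\mathrm L}_SR\to R$. It is therefore symmetric, and
$D(\phi)=\phi$. Applying $D$ to the triangle defining $C$ now gives an
exact triangle
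\[
D(C)\longrightarrow R\xrightarrow{\ \phi\ }D(R)\longrightarrow D(C)[1].
\]
Hence $D(C)[1]\cong C$.
\end{proof}

We now pass to the standard grading. Choose $d$ linear forms of $S$
whose images are a system of parameters for $R$, and let $P\subseteq S$
be the polynomial ring they generate. Local duality over $P$ gives
$\cD\cong\RHom_P(R,P)(-d)$ in the derived category of graded
$P$-modules. Thus $\phi$ induces a map $R\to\Hom_P(R,P)(-d)$, and we
use the notation \eqref{defect} with $M=R$.

For each face $\sigma$, the polynomial ring $I_\sigma$ is finite over
$P$, so the map $[P]_1\to[I_\sigma]_1$ is surjective. Also, $G_m$
depends only on the first $m$ of the variables $\theta_j$. We may
therefore choose a basis $\theta_1,\ldots,\theta_d$ of $[P]_1$, one
element at a time, so that for $0\leq m<d$:
\begin{enumerate}
\item[(a)] $\theta_{m+1}$ is filter-regular on $G_m$;
\item[(b)] $\theta_1,\ldots,\theta_{m+1}$ are linearly independent in
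$I_\sigma$ whenever $|\sigma|>m$.
\end{enumerate}
At each step these conditions exclude only finitely many proper
subspaces.

Let $K_m$ be the Koszul complex of $P$ on $\theta_1,\ldots,\theta_m$,
in positions $-m,\ldots,0$. Tensor products with $K_m$ are taken over
$P$. We have $K_m\otimes\cD\cong\RHom_P(R,P_m)(-d)$, whose cohomology
in position zero is $Q_m$. Since $\HH^1(K_m\otimes R)=0$, we obtain an
exact sequence
\begin{equation}\label{compare}
\HH^{-1}(K_m\otimes C)\to R/(\theta_1,\ldots,\theta_m)R
\xrightarrow{\ \phi_m\ }Q_m\to\HH^0(K_m\otimes C)\to0 .
\end{equation}
In particular, $G_m\cong\HH^0(K_m\otimes C)$.

Condition (b) determines the Koszul cohomology of $I_\sigma$. Write
$s=|\sigma|$. If $s>m$, then $K_m\otimes I_\sigma$ is a resolution of a
polynomial ring in $s-m$ variables. If $s\leq m$, then
$\theta_1,\ldots,\theta_s$ generate the maximal ideal of $I_\sigma$,
and so
\begin{equation}\label{koszul}
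\HH^{-l}(K_m\otimes I_\sigma)\cong k(-l)^{\binom{m-s}{l}} .
\end{equation}

\begin{lemma}\label{faces}
For $0\leq i\leq 2r$ we have $f_i(\Delta)=\dim_k[\phi_i(R)]_{i+1}$.
\end{lemma}

\begin{proof}
If $|\sigma|\leq i$, then by \eqref{koszul} the cohomology of
$K_i\otimes J_\sigma$ lies in degrees at most $i$. If $|\sigma|>i$,
then it is a cyclic module in position zero, generated in degree
$|\sigma|$. Thus $[\HH^j(K_i\otimes J_\sigma)]_{i+1}$ is $k$ when
$|\sigma|=i+1$ and $j=0$, and is zero otherwise.

The ring $R$ is built from one copy of $J_\sigma$ for each face, so
$[R/(\theta_1,\ldots,\theta_i)R]_{i+1}$ has dimension $f_i(\Delta)$.
The complex $C$ is built from objects $J_\sigma[-b]$ with $b\geq0$, so
$[\HH^{-1}(K_i\otimes C)]_{i+1}=0$. The lemma follows from
\eqref{compare}.
\end{proof}

For $X\in\cT$ we set
\[
T_m(X)=[\HH^0(\mathrm R\Gamma_\m(K_m\otimes X))]_r .
\]
This is a cohomological functor, so $\dim_kT_m$ is subadditive on
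extensions.

\begin{lemma}\label{values}
Let $r\leq m\leq2r$.
\begin{enumerate}
\item $c_m=\dim_kT_m(C)$.
\item Suppose $b\geq0$. If $b+|\sigma|=r$, then $T_m(J_\sigma[-b])$ has
dimension $\binom{m-|\sigma|}{r-|\sigma|}$. Otherwise it is zero.
\item $T_m(I_\sigma[-b])=0$ for every integer $b\neq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show by induction on $j$ that $\HH^q(K_j\otimes C)$ has finite
length for all $q<0$. For $j=0$ this module is zero. The module
$\HH^q(K_{j+1}\otimes C)$ is an extension of the kernel of
$\theta_{j+1}$ on $\HH^{q+1}(K_j\otimes C)$ by a quotient of
$\HH^q(K_j\otimes C)$. The quotient has finite length by induction. The
kernel has finite length by induction if $q<-1$, and by condition (a)
if $q=-1$.

Consequently, in the spectral sequence with terms
$\HH^p_\m(\HH^q(K_m\otimes C))$, the terms with $p>0$ and $q<0$ vanish.
The abutment in total degree zero is therefore $\HH^0_\m(G_m)$, which
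proves Part 1.

If $|\sigma|\leq m$, then $K_m\otimes I_\sigma$ has cohomology of
finite length, and $\mathrm R\Gamma_\m$ leaves it unchanged. In this
case Parts 2 and 3 follow from \eqref{koszul}.

If $|\sigma|>m$, let $A$ be the polynomial ring
$I_\sigma/(\theta_1,\ldots,\theta_m)I_\sigma$, which has positive
dimension. Then
\[
T_m(J_\sigma[-b])=[\HH^{-b}_\m(A)]_{r-|\sigma|},\qquad
T_m(I_\sigma[-b])=[\HH^{-b}_\m(A)]_{r}.
\]
The first space is zero for $b\geq0$, since $A$ has positive depth. The
second is zero for all $b$, since the local cohomology of $A$ lies in
negative degrees.
\end{proof}

The ring $R/(\theta_1,\ldots,\theta_d)R$ is a quotient of a polynomial
ring in $n-d$ variables, so $h_b\leq\binom{n-d+b-1}{b}$. We combine
this with \eqref{cyclic}, Proposition \ref{bound}, and Lemmas
\ref{faces} and \ref{values}. The result is
\begin{equation}\label{master}
f_i(\Delta)\leq f_i(C(n,d))+\sum_{m=i}^{2r}\binom{m-r}{i-r}\dim_kT_m(C)
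\qquad(r\leq i\leq2r).
\end{equation}

\begin{theorem}\label{even}
Let $\Delta$ be an orientable pseudomanifold of dimension $2r\geq2$
with vanishing middle homology. Then $\Delta$ satisfies the upper
bound.
\end{theorem}

\begin{proof}
For $i<r$ we have $f_i(\Delta)\leq\binom n{i+1}=f_i(C(n,d))$. By
\eqref{master}, it remains to show that $T_m(C)=0$ for
$r\leq m\leq2r$. By Lemma \ref{cone}, we may apply Lemma \ref{cut} and
Proposition \ref{selfdual} to $C$.

The object $C^+$ is built from objects $J_\sigma[-b]$ with $b\geq0$ and
$2b+|\sigma|>2r$. These satisfy $b+|\sigma|>r$, so $T_m(C^+)=0$ by
Part 2 of Lemma \ref{values}.

The object $C^-$ is a direct summand of an object built from objects
$I_\sigma[-b]$ with $2b+|\sigma|<2r$. These satisfy $b<r$, so
$T_m(C^-)=0$ by Part 3 of the same lemma. The exact sequence
$T_m(C^-)\to T_m(C)\to T_m(C^+)$ completes the proof.
\end{proof}

\begin{theorem}\label{general}
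Every orientable pseudomanifold of dimension $2r\geq2$ with $n$
vertices satisfies inequality \eqref{error} for $r\leq i\leq2r$.
\end{theorem}

\begin{proof}
By \eqref{layers}, Part 1 of Lemma \ref{cone}, and Part 2 of Lemma
\ref{values}, we have
\[
\dim_kT_m(C)\leq\sum_{|\sigma|\leq r}
\binom{m-|\sigma|}{r-|\sigma|}\bar\beta_r(\sigma).
\]
Substitute this into \eqref{master}. For a face with $s$ vertices, the
coefficient of $\bar\beta_r(\sigma)$ is
\[
\sum_{m=i}^{2r}\binom{m-r}{i-r}\binom{m-s}{r-s}
=\binom{i-s}{i-r}\sum_{m=i}^{2r}\binom{m-s}{i-s}
=\binom{i-s}{i-r}\binom{2r+1-s}{2r-i}. \qedhere
\]
\end{proof}

We pass to odd dimension by summing over vertex links, as Hersh-Novik
do in \cite{HN}.

\begin{theorem}\label{odd}
Let $\Delta$ be an orientable pseudomanifold of odd dimension with
vanishing middle homology. Then $\Delta$ satisfies the upper bound.
\end{theorem}

\begin{proof}
In dimension one, $\Delta$ is a disjoint union of cycles and has $n$
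edges. Suppose $\dim\Delta=2r+1$ with $r\geq1$. The link of each vertex
is an orientable pseudomanifold of dimension $2r$ with vanishing middle
homology and at most $n-1$ vertices. The expression \eqref{cyclic} is
nondecreasing in $n$, so for $1\leq i\leq 2r+1$ Theorem \ref{even}
gives
\[
(i+1)f_i(\Delta)=\sum_vf_{i-1}(\lk v)\leq n\,f_{i-1}(C(n-1,2r+1)).
\]
The polytope $C(n,2r+2)$ is $(r+1)$-neighborly. Its vertex figures are
thus $r$-neighborly simplicial $(2r+1)$-polytopes with $n-1$ vertices.
The same double count shows that the right side equals
$(i+1)f_i(C(n,2r+2))$.
\end{proof}

\begin{remark}
Inequality \eqref{error} is an equality for every connected closed
surface that is orientable over $k$. Orientability cannot be omitted
from Theorem \ref{main}. The projective plane with six vertices has
vanishing middle homology over $\mathbb Q$ and has ten triangles, while
$C(6,3)$ has eight.
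\end{remark}

\section{Two Examples}

Both examples come from a construction of S. Klee and Novik.

\begin{definition}
We write the faces of the boundary of the $e$-dimensional
cross-polytope as words of length $e$ in the symbols $+$, $-$, $0$. The
facets are the words in which $0$ does not occur. Let $B(j,e)$ be the
subcomplex generated by the facets with at most $j$ sign changes.
\end{definition}

For $0\leq j\leq e-2$, the complex $B(j,e)$ is a combinatorial manifold
whose boundary is homeomorphic to $S^j\times S^{e-j-2}$ \cite{KN}.

We also use one bistellar move. Suppose $\tau\cup\{a\}$ and
$\tau\cup\{b\}$ are distinct facets of a four-dimensional
pseudomanifold, and $\{a,b\}$ is not an edge. To \emph{flip} this pair
is to replace it by the four facets $(\tau\setminus\{v\})\cup\{a,b\}$
with $v\in\tau$. A flip preserves the vertex set and the piecewise
linear homeomorphism type. It increases $f_4$ by two, and the only edge
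it creates is $\{a,b\}$. By \eqref{cyclic},
$f_4(C(n,5))=2\binom{n-3}{2}$.

\begin{example}\label{witt}
We show that intersection homology cannot replace homology in Theorem
\ref{main}.

The complex $B=B(2,5)$ lies in a $4$-sphere $\Sigma$ and has
$2(1+4+6)=22$ facets. Let $N$ be the complex generated by the other ten
facets of $\Sigma$. Changing the signs in the even positions identifies
$N$ with $B(1,5)$. Under adjacency, the ten facets of $B(1,5)$ form a
cycle, in which consecutive words differ in the positions
$1,2,3,4,5,1,2,3,4,5$. Hence $\partial B=\partial N$ has $50-20=30$
facets. Attaching to $B$ the cone over $\partial B$ with a new apex $w$
gives an orientable pseudomanifold with $11$ vertices and $52$ facets.

Taking every other edge of the cycle just described divides the facets
of $B(1,5)\subseteq B$ into five pairs, which differ in the positions
$1,3,5,2,4$. Antipodal vertices of $\Sigma$ are not joined by edges, so
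we may flip all five pairs. The resulting complex $\Delta$ has
\[
f_4(\Delta)=62>56=f_4(C(11,5)).
\]

The only singular point of $\Delta$ is $w$, and its link is
$S^2\times S^1$. Thus all two-dimensional links are spheres, and
$\Delta$ is a normal Witt space. By the formula for isolated
singularities \cite[Section 6.1]{GM}, the middle perversity
intersection homology of $\Delta$ in degree two is the image of
\[
\HH_2(B)\longrightarrow\HH_2(B,\partial B)\cong\HH_2(\Sigma,N).
\]
This map factors through $\HH_2(\Sigma)=0$. Hence every link of
positive even dimension has zero middle intersection homology, although
$\Delta$ does not satisfy the upper bound.
\end{example}

\begin{example}\label{pinched}
We show that inequality \eqref{novik} cannot replace the vanishing of
middle homology in Theorem \ref{main}.

A facet of the six-dimensional cross-polytope lies in $B(2,6)$ exactly
when it has at most two sign changes when read cyclically. The facets
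of $\partial B(2,6)$ are therefore the rotations of the words $0y$,
where $y$ is a word of five signs with exactly two sign changes. This
is a triangulation of $S^2\times S^2$ with $12$ vertices and
$6\cdot2\cdot\binom42=72$ facets.

The facets $(0,+,-,+,+,+)$ and $(0,+,-,-,+,+)$ differ in one position.
The six rotations of this pair involve twelve distinct facets and six
distinct pairs of antipodal vertices. Flipping all six pairs gives a
triangulation with $84$ facets.

The facets $(0,+,+,+,-,+)$ and $(0,-,-,-,+,-)$ are untouched by these
flips and have no common vertex. Replace each of them by the cone over
its boundary, using the same new apex for both. We obtain an orientable
pseudomanifold $\Delta$ with $13$ vertices and
\[
f_4(\Delta)=84-2+10=92>90=f_4(C(13,5)).
\]
The underlying space is $S^2\times S^2$ with two points identified, so
$\beta_1(\Delta)=1$ and $\beta_2(\Delta)=2$. The link of every edge is
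a sphere. Thus \eqref{novik} holds for every link of positive even
dimension.
\end{example}

\begin{remark}
The complex of Example \ref{pinched} is not normal, since the link of
the new vertex is disconnected. We do not know whether \eqref{novik}
suffices for normal pseudomanifolds.
\end{remark}

\end{document}
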